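\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{defi}{Definition}[section]
\newtheorem{satz}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{\bar\partial}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Bounded products of Hankel operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hankel products, Toeplitz products, paraproducts, Carleson measures}

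\begin{abstract}
We characterize the pairs of square integrable symbols, scalar or matrix-valued, for which the product $\Gamma_A^*\Gamma_B$ of two Hankel operators is bounded on the Hardy space. This answers a question going back to Sarason. The criterion consists of the known necessary Poisson condition and two testing conditions on explicit finite-dimensional subspaces. It is derived from an exact formula which splits a Hankel product into local terms and two paraproducts. We also prove a Nehari theorem for products.
\end{abstract}
\maketitle

\section{Introduction}

Products of two Hankel operators on the Hardy space measure the failure of Toeplitz operators to multiply. They have been studied in connection with Douglas algebras \cite{ACS}, \cite{V}, block Toeplitz operators \cite{GZ}, weighted inequalities for the Hilbert transform \cite{S}, \cite{CU}, \cite{Z}, and dyadic paraproducts \cite{PS}, \cite{BP}.

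A single scalar Hankel operator is bounded if and only if its symbol lies in BMO, and it suffices to test it on reproducing kernels \cite{Bo}. A product may be bounded although neither factor is, because one symbol can be flat where the other oscillates. The problem of describing the bounded products goes back to Sarason \cite{S}. A natural Poisson condition is necessary, and Zheng \cite{Z} showed that a version of it with exponent $2+\varepsilon$ is sufficient. By Nazarov's counterexample \cite{N}, the Poisson condition itself is not sufficient.

The companion problem for Toeplitz products $T_aT_{\bar b}$ with outer $a,b$ is equivalent to the two-weight problem for the Hilbert transform. That problem was solved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}. Their theorem does not settle the Hankel case. A Hankel operator sees only the oscillation of its symbol, so no fixed pair of weights is given. To our knowledge, no characterization of bounded Hankel products has been available, even for scalar symbols.

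The dyadic model is better understood. With Hankel products as their motivation, Blasco and Pott \cite{BP} proved the formula
\begin{equation}\label{dyadic}
\pi_B^*\pi_F=\Lambda_{\Delta(B,F)}+D_{B,F}
\end{equation}
for operator-valued paraproducts; see also \cite{PS}. Here $\Lambda_{\Delta(B,F)}$ is a sum of two paraproducts built from the bilinear sweep of the symbols, and $D_{B,F}$ is diagonal in the Haar basis. In this paper we find a counterpart of (\ref{dyadic}) for Hankel operators and use it to solve Sarason's problem, for matrix symbols of any size.

\medskip

Let $\lambda$ be normalized Lebesgue measure on $\T$. For $z\in\D$ and a scalar, vector or matrix function $u\in L^1(\T)$, put
$$
k_z(\zeta)=\frac{(1-|z|^2)^{1/2}}{1-\bar z\zeta},\qquad
m_zu=\int_\T u\,|k_z|^2d\lambda=u_+(z)+u_-(z),
$$
where $u_+(z)=\sum_{j\ge0}\hat u(j)z^j$ and $u_-(z)=\sum_{j\ge1}\hat u(-j)\bar z^j$. Both $u_+$ and $u_-$ have radial limits a.e., and these add up to $u$. On $L^2$, the maps $u\mapsto u_\pm$ are the Riesz projections $P_\pm$, and $T_uf=P_+(uf)$. Inner products are linear in the first variable. We write $|\cdot|$ for Euclidean norms and $\|\cdot\|$ for $L^2$ norms and operator norms.

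Throughout, $A$ and $B$ are $n\times d$ matrix functions with entries in $H^2$. For a $\C^n$-valued analytic polynomial $f$ we set
$$\Gamma_Bf=P_-(B^*f).$$
Every Hankel operator with a square integrable matrix symbol has this form. The case $n=1$ below covers finite sums $\sum_{i=1}^d\Gamma_{a_i}^*\Gamma_{b_i}$ of scalar products.

\begin{defi}
We say that $\Gamma_A^*\Gamma_B$ is bounded if $|\la\Gamma_Bf,\Gamma_Ag\ra|\le C\|f\|\|g\|$ for all analytic polynomials $f,g$. The least such $C$ is denoted by $\|\Gamma_A^*\Gamma_B\|$.
\end{defi}

We shall see that boundedness forces $AB^*\in L^2$. Under this condition the product can be applied to every $h\in H^2(\C^n)$, giving the analytic function
\begin{equation}\label{X}
Xh=(AB^*h)_+-A\,(B^*h)_+ .
\end{equation}
We write $X^*$ for the map obtained by interchanging $A$ and $B$.

\begin{defi}
Let $\Var_zB=m_z(B^*B)-B(z)^*B(z)$ and
$$\sS=\sup_{z\in\D}\|(\Var_zA)^{1/2}(\Var_zB)^{1/2}\|.$$
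Let $\EE_B=\{e+B\xi: e\in\C^n,\ \xi\in\C^d\}\subset H^2(\C^n)$, and define $\EE_A$ likewise. If $AB^*\in L^2$, let $\sT,\sT^*\in[0,\infty]$ be the least constants such that
$$\|X(hk_z)\|\le\sT\|hk_z\|,\qquad \|X^*(gk_z)\|\le\sT^*\|gk_z\|$$
for all $z\in\D$, $h\in\EE_B$ and $g\in\EE_A$. The norms are taken in $H^2$.
\end{defi}

Our main result, Theorem \ref{main}, says that $\Gamma_A^*\Gamma_B$ is bounded if and only if $AB^*\in L^2$ and these three constants are finite, and that
$$\max(\tfrac12\sS,\sT,\sT^*)\le\|\Gamma_A^*\Gamma_B\|\le\sS+2(n+d+1)(\sT+\sT^*).$$
For scalar symbols $a,b$, one test vector per point is enough (Theorem \ref{scalar}). With $a^z=(a-a(z))k_z$ and $b^z=(b-b(z))k_z$, the product is bounded if and only if $ab\in H^2$ and, uniformly in $z\in\D$,
\begin{equation}\label{three}
\|a^z\|\|b^z\|\le C,\qquad \|Xb^z\|\le C\|b^z\|,\qquad \|X^*a^z\|\le C\|a^z\|.
\end{equation}

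Section \ref{sec:2} describes how a Hankel product acts on multiples of reproducing kernels. In Section \ref{sec:3} we replace the Poisson average of $f$ by its best local approximation from $\EE_B$, and prove a Carleson embedding theorem for these averages. Section \ref{sec:4} contains the product formula, the main theorem, and criteria for general Toeplitz products and for compactness. In Section \ref{sec:5} we treat scalar symbols. We also show there that every bounded scalar Hankel product is a compression of a two-weight Riesz projection with the same norm.

The use of weighted averages and paraproducts to exploit testing conditions comes from Nazarov, Treil and Volberg \cite{NTV}. Treil \cite{T} used Green's formula to prove the reproducing kernel thesis for a single Hankel operator. We do not use the two-weight theorem of \cite{LSSU}, \cite{L}. We do not know whether the linear dependence on $n+d$ above is optimal.

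\section{Hankel products and reproducing kernels}\label{sec:2}

We begin with the necessary conditions. The estimate for $\sS$ is the known argument of Treil and Zheng (see \cite{S}, \cite{Z}, \cite{GZ}).

\begin{prop}\label{nec}
Suppose that $\Gamma_A^*\Gamma_B$ is bounded. Then $AB^*\in L^2$, the associated operator on $H^2(\C^n)$ is given by (\ref{X}), and $\max(\frac12\sS,\sT,\sT^*)\le\|X\|$.
\end{prop}

\proof
Take $f$ constant, and then $g$ constant, in the form $\la\Gamma_Bf,\Gamma_Ag\ra$. This shows that the nonnegative and the nonpositive Fourier coefficients of $AB^*\in L^1$ are square summable, so $AB^*\in L^2$. The operator associated with the form agrees with (\ref{X}) on polynomials. It therefore agrees with it on $H^2$, since $h\mapsto Xh(w)$ is continuous for each $w\in\D$. By symmetry its adjoint is $X^*$. Hence $\sT,\sT^*\le\|X\|$.

Fix $z$ and let $\theta(\zeta)=(\zeta-z)/(1-\bar z\zeta)$. Define $L_B:\C^d\to H^2(\C^n)$ by
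$$L_B\xi=P_+(B\bar\theta k_z\xi)=(B-B(z))\bar\theta k_z\xi .$$
Then $L_B^*L_B=\Var_zB$. For a polynomial $f$, the function $\theta\,\Gamma_Bf$ is orthogonal to $\theta H^2$, so its analytic part is $k_z$ times a constant vector. Since $\bar\theta k_z\perp H^2$, this vector is $L_B^*f$. Thus
$$\theta\,\Gamma_Bf=\Gamma_B(\theta f)+k_zL_B^*f$$
is an orthogonal decomposition. Together with the same formula for $A$, it gives
\begin{equation}\label{displ}
X-T_\theta^*XT_\theta=L_AL_B^* .
\end{equation}
The norm of the right hand side is $\|(\Var_zA)^{1/2}(\Var_zB)^{1/2}\|$, so $\sS\le2\|X\|$.
\qed

\medskip

For the rest of this section we assume only that $AB^*\in L^2$. Checking on $u=\zeta^j$, one finds that
$$(uk_z)_+=k_z\,(u_++u_-(z))\qquad(u\in L^1).$$
Inserting this in (\ref{X}) yields, for $h\in H^2(\C^n)$,
\begin{equation}\label{res}
X(hk_z)=k_z\,\big[Xh+(AB^*h)_-(z)-A\,(B^*h)_-(z)\big].
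\end{equation}
The bracket differs from $Xh$ by an element of $\EE_A$ which depends antianalytically on $z$. This is the property of $X$ that drives the proof.

\begin{lemm}\label{theta}
Let $h,g\in H^2(\C^n)$ with $Xh\in H^2$, and put $\Theta_{h,g}(z)=\la X(hk_z),gk_z\ra$. Then $\Theta_{h,g}$ is smooth in $\D$, and
$$\partial\db\,\Theta_{h,g}=-\la\db(B^*h)_-,\db(A^*g)_-\ra .$$
If $|\Theta_{h,g}(z)|\le C\,m_z(|h|^2+|g|^2)$ in $\D$, then $\int_\T|\Theta_{h,g}(r\zeta)|\,d\lambda\to0$ as $r\to1$.
\end{lemm}

\proof
Write $F=(B^*h)_-$. By (\ref{res}),
$$\Theta_{h,g}(z)=m_z\la Xh,g\ra+\la(AB^*h)_-(z),g(z)\ra-\la F(z),m_z(A^*g)\ra .$$
The first term is harmonic. The second term is antianalytic, and so is $\la F,(A^*g)_+\ra$. Hence $\Theta_{h,g}+\la F,(A^*g)_-\ra$ is harmonic, which gives the first claim.

The radial limit of $\Theta_{h,g}$ is $\la Xh+(AB^*h)_--AF,g\ra$ a.e. By (\ref{X}), this equals $\la AB^*h-AB^*h,g\ra=0$. The Poisson integrals $m_{r\zeta}(|h|^2+|g|^2)$ are uniformly integrable, so the second claim follows.
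\qed

\medskip

Since $X$ is not yet known to be bounded, the following symmetry needs proof.

\begin{cor}\label{sym}
If $\sT$ and $\sT^*$ are finite, then for $h\in\EE_B$, $g\in\EE_A$ and $z\in\D$,
$$\la X(hk_z),gk_z\ra=\la hk_z,X^*(gk_z)\ra .$$
\end{cor}

\proof
Testing at $z=0$ gives $Xh,X^*g\in H^2$, so Lemma \ref{theta} applies to both sides. Their difference is harmonic in $z$, and its $L^1$ means over circles tend to zero. It therefore vanishes.
\qed

\section{Weighted averages and Carleson embeddings}\label{sec:3}

For $0<r\le1$ let $d\mu_r=\frac2\pi\log^+\frac r{|z|}\,dx\,dy$, and let $\mu=\mu_1$. Green's formula reads
\begin{equation}\label{green}
\int\partial\db u\,d\mu_r=\int_\T u(r\zeta)\,d\lambda-u(0)\qquad(u\in C^\infty(\D),\ r<1).
\end{equation}
In sums, $\delta$ runs over the two operators $\partial,\db$, and $\bar\delta$ denotes the other one. Thus $(\delta u)^*=\bar\delta(u^*)$.

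\begin{lemm}\label{convex}
Let $W$ be a smooth positive definite matrix function on $\D$, let $x$ be a harmonic vector function, and let $u=W^{-1}x$. Then
$$\partial\db\la Wu,u\ra=\sum_\delta|W^{1/2}\delta u|^2-\la(\partial\db W)u,u\ra .$$
\end{lemm}

\proof
We have $\partial(x^*W^{-1}x)=(\db x)^*u+u^*\partial x-u^*(\partial W)u$. Applying $\db$ gives
$$\big((\db x)^*-u^*\partial W\big)\db u+(\partial u)^*\big(\partial x-(\partial W)u\big)-u^*(\partial\db W)u .$$
It remains to use $\delta x-(\delta W)u=W\delta u$.
\qed

\medskip

Let $\bb$ be an $n\times p$ matrix function whose columns are linearly independent elements of $H^2(\C^n)$. For $f\in L^2(\C^n)$ define
\begin{equation}\label{phi}
U(z)=m_z(\bb^*\bb),\qquad \phi(z)=U(z)^{-1}m_z(\bb^*f).
\end{equation}
The matrix $U$ is harmonic and positive definite. The function $\bb\,\phi(z)$ is the orthogonal projection of $f$ onto the span of the columns of $\bb$ in $L^2(|k_z|^2d\lambda)$. Hence
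\begin{equation}\label{proj}
m_z|f|^2-\la U\phi,\phi\ra(z)=\min_{\xi\in\C^p}m_z|f-\bb\xi|^2\ge0 .
\end{equation}
Lemma \ref{convex}, (\ref{green}) and (\ref{proj}) give the square function estimate
\begin{equation}\label{bessel}
\int\sum_\delta|U^{1/2}\delta\phi|^2\,d\mu\le\|f\|^2 .
\end{equation}

The next result is a harmonic version of the matrix-weighted Carleson embedding theorem of Culiuc and Treil \cite{CT}. The method, a one-parameter family of Bellman functions followed by a polynomial inequality, is that of \cite{CT} and \cite{NPST}. We use Schur's inequality \cite[Theorem 5.1.9]{BE}: a real polynomial $P$ of degree less than $p$ satisfies
$$\max_{[0,1]}|P|\le2p\max_{0\le s\le1}\sqrt{s(1-s)}\,|P(s)| .$$
By composing with real linear functionals, it extends to polynomials with coefficients in a seminormed space.

\begin{prop}\label{carl}
Let $M$ be a smooth Hermitian $p\times p$ matrix function with $0\le M\le\kappa^2U$ and $\nu:=-\partial\db M\ge0$. Then
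$$\int\la\nu\phi,\phi\ra\,d\mu\le4p^2\kappa^2\|f\|^2\qquad(f\in L^2(\C^n)).$$
\end{prop}

\proof
We may assume $\kappa=1$. For $0\le s<1$ let $W_s=(1-s)U+sM$ and $u_s=W_s^{-1}U\phi$. By Lemma \ref{convex} and (\ref{proj}),
$$\partial\db\la W_su_s,u_s\ra\ge s\la\nu u_s,u_s\ra,\qquad
0\le\la W_su_s,u_s\ra\le\frac{m_z|f|^2}{1-s}.$$
So (\ref{green}) gives $s(1-s)\int\la\nu u_s,u_s\ra\,d\mu_r\le\|f\|^2$ for $r<1$.

Now put $w_s=\det(U^{-1}W_s)\,u_s$. This is the adjugate of the matrix $(1-s)I+sU^{-1}M$ applied to $\phi$. It is therefore a polynomial in $s$ of degree less than $p$, and $w_0=\phi$. Since $0<\det(U^{-1}W_s)\le1$, we also have
$$s(1-s)\int\la\nu w_s,w_s\ra\,d\mu_r\le\|f\|^2 .$$
Apply Schur's inequality with the seminorm $w\mapsto(\int\la\nu w,w\ra\,d\mu_r)^{1/2}$, and let $r\to1$.
\qed

\section{A product formula and the testing theorem}\label{sec:4}

Up to the end of the proof of Theorem \ref{formula}, we assume that $AB^*\in L^2$ and that $\sT,\sT^*$ are finite. Let the columns of $\bb$ and $\ba$ be bases of $\EE_B$ and $\EE_A$. Each basis has at most $n+d$ elements. We let $X$ and $X^*$ act on matrix functions column by column.

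Fix analytic polynomials $f,g$. Let $U,\phi$ be as in (\ref{phi}), and define the following functions of $z$:
\begin{gather*}
V=m_z(\ba^*\ba),\qquad \psi=V^{-1}m_z(\ba^*g),\\
\beta=V^{-1}m_z(\ba^*X\bb),\qquad \gamma=U^{-1}m_z(\bb^*X^*\ba),\\
F=(B^*f)_-,\qquad G=(A^*g)_-,\qquad \bF=(B^*\bb)_-,\qquad \bG=(A^*\ba)_-,\\
\varepsilon_F=\db F-(\db\bF)\phi,\qquad \varepsilon_G=\db G-(\db\bG)\psi .
\end{gather*}
Let $\Theta(z)$ be the matrix with $\la\Theta\xi,\eta\ra=\Theta_{\bb\xi,\ba\eta}$. By Lemma \ref{theta} and Corollary \ref{sym},
\begin{equation}\label{Theta}
\partial\db\Theta=-(\db\bG)^*\db\bF,\qquad
|\la\Theta\xi,\eta\ra|\le\min(\sT,\sT^*)\,|U^{1/2}\xi|\,|V^{1/2}\eta| .
\end{equation}

\begin{lemm}\label{eps}
If $\ba\eta=e+A\xi$ with $e\in\C^n$ and $\xi\in\C^d$, then $\la V\db\psi,\eta\ra=\la\varepsilon_G,\xi\ra$ in $\D$. The corresponding statement holds for $\bb,B,U,\phi,\varepsilon_F$. In particular,
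$$|\la\varepsilon_F,\varepsilon_G\ra|\le\sS\,|U^{1/2}\db\phi|\,|V^{1/2}\db\psi| .$$
\end{lemm}

\proof
Differentiating $V\psi=m_z(\ba^*g)$ gives
$$V\db\psi=\db m_z(\ba^*g)-\big(\db m_z(\ba^*\ba)\big)\psi .$$
Multiply on the left by $\eta^*$ and use $\eta^*\ba^*=e^*+\xi^*A^*$. The terms containing $e$ vanish because $g$ and $\ba$ are analytic. The remaining terms give $\la\varepsilon_G,\xi\ra$.

At a given point $z$, choose $e=-A(z)\xi$. Then $|V^{1/2}\eta|=|(\Var_zA)^{1/2}\xi|$, so
$$|\la\varepsilon_G,\xi\ra|\le|V^{1/2}\db\psi|\,|(\Var_zA)^{1/2}\xi|\qquad(\xi\in\C^d).$$
Thus $\varepsilon_G=(\Var_zA)^{1/2}y$ with $|y|\le|V^{1/2}\db\psi|$. The same argument applies to $\varepsilon_F$, and the last claim follows.
\qed

\medskip

We can now state the counterpart of (\ref{dyadic}). The first two terms on its right hand side play the role of the diagonal part. The last two are paraproducts, whose symbols are the weighted averages of $X\bb$ and $X^*\ba$.

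\begin{satz}\label{formula}
At every point of $\D$,
\begin{multline}\label{prod}
\la\db F,\db G\ra+\partial\db\la\Theta\phi,\psi\ra
=\la\varepsilon_F,\varepsilon_G\ra+\sum_\delta\la\Theta\,\delta\phi,\delta\psi\ra\\
+\sum_\delta\la V(\delta\beta)\phi,\delta\psi\ra+\sum_\delta\la U\delta\phi,(\delta\gamma)\psi\ra .
\end{multline}
\end{satz}

\proof
Since $U$ and $U\phi$ are harmonic, $\partial\db\phi=-U^{-1}\sum_\delta(\bar\delta U)\,\delta\phi$. Likewise $\partial\db\psi=-V^{-1}\sum_\delta(\bar\delta V)\,\delta\psi$. The product rule therefore gives
\begin{align*}
\partial\db(\psi^*\Theta\phi)={}&\psi^*(\partial\db\Theta)\phi+\sum_\delta(\delta\psi)^*\Theta\,\delta\phi
+\sum_\delta(\delta\psi)^*\big(\delta\Theta-(\delta V)V^{-1}\Theta\big)\phi\\
&+\sum_\delta\psi^*\big(\bar\delta\Theta-\Theta U^{-1}\bar\delta U\big)\delta\phi .
\end{align*}
The two brackets are $V\delta(V^{-1}\Theta)$ and $[U\delta(U^{-1}\Theta^*)]^*$.

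By (\ref{res}), $X(\bb k_z)=k_z(X\bb+\ba\,c(z))$, where $c$ is the antianalytic matrix function determined by
$$\ba\,c(z)=(AB^*\bb)_-(z)-A\,\bF(z).$$
Hence $V^{-1}\Theta=\beta+c$ and $\partial c=0$. For fixed $z$, the function $\ba\,(\db c)(z)\phi(z)$ is a constant vector minus $A\,(\db\bF)(z)\phi(z)$. So Lemma \ref{eps} gives
$$\sum_\delta(\delta\psi)^*V\delta(V^{-1}\Theta)\phi=\sum_\delta\la V(\delta\beta)\phi,\delta\psi\ra-\la(\db\bF)\phi,\varepsilon_G\ra .$$
By Corollary \ref{sym}, $\Theta^*$ is the matrix which replaces $\Theta$ when $A$ and $B$ are interchanged. The same argument then gives
$$\sum_\delta\psi^*[U\delta(U^{-1}\Theta^*)]^*\delta\phi=\sum_\delta\la U\delta\phi,(\delta\gamma)\psi\ra-\la\varepsilon_F,(\db\bG)\psi\ra .$$
Finally, $\psi^*(\partial\db\Theta)\phi=-\la(\db\bF)\phi,(\db\bG)\psi\ra$ by (\ref{Theta}). Since $\db F=(\db\bF)\phi+\varepsilon_F$ and $\db G=(\db\bG)\psi+\varepsilon_G$, the three terms carrying a minus sign add up to $\la\varepsilon_F,\varepsilon_G\ra-\la\db F,\db G\ra$. This proves (\ref{prod}).
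\qed

\begin{satz}\label{main}
Let $A,B$ be $n\times d$ matrix functions with entries in $H^2$. Then $\Gamma_A^*\Gamma_B$ is bounded if and only if $AB^*\in L^2$ and $\sS,\sT,\sT^*$ are finite. In this case
$$\max(\tfrac12\sS,\sT,\sT^*)\le\|\Gamma_A^*\Gamma_B\|\le\sS+2(n+d+1)(\sT+\sT^*).$$
\end{satz}

\proof
Necessity and the lower bound are Proposition \ref{nec}. For the converse, let $f,g$ be analytic polynomials with $\|f\|=\|g\|=1$, and integrate (\ref{prod}) against $\mu_r$.

The functions $F,G$ are antianalytic, vanish at $0$, and have the $L^2$ boundary values $\Gamma_Bf$, $\Gamma_Ag$. So (\ref{green}) gives
$$\int\la\db F,\db G\ra\,d\mu_r\to\la\Gamma_Bf,\Gamma_Ag\ra\qquad(r\to1).$$
By (\ref{Theta}) and (\ref{proj}), $|\la\Theta\phi,\psi\ra|\le\min(\sT,\sT^*)(m_z|f|^2\,m_z|g|^2)^{1/2}$. Hence, again by (\ref{green}),
$$\Big|\int\partial\db\la\Theta\phi,\psi\ra\,d\mu_r\Big|\le2\min(\sT,\sT^*).$$
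By Lemma \ref{eps}, (\ref{Theta}) and (\ref{bessel}), the integrals of the first two terms on the right of (\ref{prod}) have modulus at most $\sS$ and $\min(\sT,\sT^*)$, respectively.

For the first paraproduct, put
$$M=m_z\big((X\bb)^*X\bb\big)-\beta^*V\beta .$$
We apply (\ref{proj}) to $\ba$ and the function $X\bb\xi$, and then use (\ref{res}). This gives
$$0\le\la M\xi,\xi\ra=\min_\eta m_z|X\bb\xi-\ba\eta|^2\le\|X(\bb\xi k_z)\|^2\le\sT^2\la U\xi,\xi\ra .$$
By Lemma \ref{convex} with $W=V$ and $u=\beta\xi$,
$$\nu:=-\partial\db M=\sum_\delta(\delta\beta)^*V\,\delta\beta\ge0 .$$
Proposition \ref{carl} and (\ref{bessel}) now yield
\begin{align*}
\int\Big|\sum_\delta\la V(\delta\beta)\phi,\delta\psi\ra\Big|\,d\mu
&\le\Big(\int\la\nu\phi,\phi\ra\,d\mu\Big)^{1/2}\Big(\int\sum_\delta|V^{1/2}\delta\psi|^2d\mu\Big)^{1/2}\\
&\le2(n+d)\sT .
\end{align*}
By symmetry, the second paraproduct contributes at most $2(n+d)\sT^*$. Altogether,
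$$|\la\Gamma_Bf,\Gamma_Ag\ra|\le\sS+3\min(\sT,\sT^*)+2(n+d)(\sT+\sT^*),$$
which implies the stated bound.
\qed

\medskip

The theorem also decides the boundedness of a product of two Toeplitz operators with arbitrary square integrable symbols. Here boundedness is again understood for the form on polynomials.

\begin{cor}\label{toep}
Let $\Phi,\Psi$ be $d\times n$ matrix functions in $L^2$, and let $A^*=P_-\Phi$ and $B^*=P_-\Psi$. Then $T_\Phi^*T_\Psi$ is bounded if and only if $\Phi^*\Psi\in L^\infty$ and $A,B$ satisfy the conditions of Theorem \ref{main}.
\end{cor}

\proof
For analytic polynomials $f,g$,
$$\la T_\Psi f,T_\Phi g\ra=\la\Psi f,\Phi g\ra-\la\Gamma_Bf,\Gamma_Ag\ra .$$
If $f,g$ are replaced by $\zeta^Nf,\zeta^Ng$, the first term on the right is unchanged, and the second tends to $0$ as $N\to\infty$. So boundedness of $T_\Phi^*T_\Psi$ implies $\Phi^*\Psi\in L^\infty$. The rest follows from the identity and Theorem \ref{main}.
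\qed

\medskip

For bounded symbols, compact Hankel products are described in \cite{ACS}, \cite{V}, \cite{Z}, \cite{GZ}. The following criterion makes no such assumption on the symbols.

\begin{cor}
Let $\Gamma_A^*\Gamma_B$ be bounded, and let $\tau_N$ be the sum $\sS+\sT+\sT^*$ for the symbols $(\bar\zeta^NA)_+$ and $(\bar\zeta^NB)_+$. The essential norm of $\Gamma_A^*\Gamma_B$ is comparable to $\limsup_N\tau_N$, with constants depending only on $n+d$. In particular, the product is compact if and only if $\tau_N\to0$.
\end{cor}

\proof
The product with these symbols is $X_N=T_{\zeta^N}^*XT_{\zeta^N}$. Iterating (\ref{displ}) with $z=0$ shows that $X-X_N$ has finite rank. On the other hand, $\|T_{\zeta^N}^*K\|\to0$ for every compact $K$. So $\|X_N\|$ converges to the essential norm of $X$, and Theorem \ref{main} applies to each $X_N$.
\qed

\section{Scalar symbols and two-weight inequalities}\label{sec:5}

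Let now $n=d=1$, with symbols $a,b\in H^2$. Recall that $a^z=(a-a(z))k_z$ and $b^z=(b-b(z))k_z$, so that $\sS=\sup_z\|a^z\|\|b^z\|$. If $ab\in H^2$, then (\ref{X}) takes the explicit form
$$Xb^z(w)=\int_\T\frac{a(\zeta)-a(w)}{1-w\bar\zeta}\,|b(\zeta)-b(z)|^2\,k_z(\zeta)\,d\lambda(\zeta).$$
Let $\sT_0$ be the least constant in the last two inequalities of (\ref{three}).

\begin{satz}\label{scalar}
The product $\Gamma_a^*\Gamma_b$ is bounded if and only if $ab\in H^2$ and (\ref{three}) holds. In this case
$$\max(\tfrac12\sS,\sT_0)\le\|\Gamma_a^*\Gamma_b\|\le13(\sS+\sT_0).$$
\end{satz}

\proof
Only the upper bound needs proof. The vectors $k_z,b^z$ are orthogonal and span $\EE_bk_z$, so we have to estimate $\|Xk_z\|$. Since $\Gamma_bk_z=\overline{(b-b(z))}\,k_z$, we have
\begin{equation}\label{Xk}
Xk_z=P_+\big[(a-a(z))\overline{(b-b(z))}\,k_z\big]\in H^2 .
\end{equation}
In particular, $|\la Xk_z,k_z\ra|\le\sS$. Comparing (\ref{Xk}) with the definition of $X^*$, we also get
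$$\la Xk_z,g\ra=(1-|z|^2)^{1/2}\,\overline{X^*g(z)}\qquad(g\in H^2).$$
Hence $|\la Xk_z,a^z\ra|\le\sT_0\|a^z\|$. Together with $\|Xb^z\|\le\sT_0\|b^z\|$, these estimates show that
$$|\Theta_{h,g}(z)|\le(\sS+2\sT_0)\|hk_z\|\|gk_z\|\qquad(h\in\EE_b,\ g\in\EE_a).$$
Both conclusions of Lemma \ref{theta} therefore hold for such $h,g$.

Fix $w\in\D$ and take $h=b-b(w)$ and $g=a-a(w)$. Then $(\bar bh)_-=(|h|^2)_-$ and $(\bar ag)_-=(|g|^2)_-$. By Lemma \ref{theta}, the function
$$2\re\Theta_{h,g}(z)+m_z|h|^2\;m_z|g|^2$$
is harmonic, and its first term tends to $0$ in $L^1$ on the circles $|z|=r$. Write its value at $w$ as a Poisson integral over such a circle, and let $r\to1$. Fatou's lemma gives
$$m_w(|g|^2|h|^2)\le2\re\la Xb^w,a^w\ra+\|a^w\|^2\|b^w\|^2\le2\sT_0\sS+\sS^2 .$$
By (\ref{Xk}), the left hand side dominates $\|Xk_w\|^2$. Thus $\sT^2\le\sT_0^2+2\sT_0\sS+\sS^2$, that is, $\sT\le\sS+\sT_0$. The same bound holds for $\sT^*$, and Theorem \ref{main} completes the proof.
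\qed

\medskip

For scalar symbols, (\ref{dyadic}) shows that a product $\pi_a^*\pi_b$ can be tested on Haar functions. The literal analogue for Hankel operators, testing on the kernels $k_z$ alone, is false. Indeed, Nazarov \cite{N} constructed $a,b\in H^2$ with $\sup_zm_z|a|^2\,m_z|b|^2<\infty$ for which $T_aT_{\bar b}$ is unbounded. Then $ab$ is bounded, $\sS<\infty$, and (\ref{Xk}) gives $\sup_z(\|Xk_z\|+\|X^*k_z\|)<\infty$. But $X=T_{a\bar b}-T_aT_{\bar b}$ is unbounded. So the tests on $a^z$ and $b^z$ cannot be replaced by tests on $k_z$.

Theorem \ref{scalar} corresponds to the BMO description of bounded Hankel operators. We close with the statement corresponding to Nehari's theorem. Its proof is a one-step extension argument, as in Parrott's proof of Nehari's theorem \cite{P}; related weighted Nehari theorems are given in \cite{TV}. Parrott's theorem says that if one corner of a $2\times2$ operator matrix is free, then the least possible norm is attained and equals the larger of the norms of the known row and the known column.

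\begin{satz}
Let $a,b\in H^2$ be nonconstant. Then $\Gamma_a^*\Gamma_b$ is bounded with norm at most $C$ if and only if there are $u,v\in L^2$ with $\hat u(j)=\hat a(j)$ and $\hat v(j)=\hat b(j)$ for all $j\ge1$, such that
\begin{equation}\label{twoweight}
\int_\T|P_-(\bar vf)|^2\,|u|^2\,d\lambda\le C^2\int_\T|f|^2\,d\lambda
\end{equation}
for all trigonometric polynomials $f$.
\end{satz}

\proof
Write $u_j,v_j$ for the Fourier coefficients of $u,v$, and put
$$Y_{jk}=\la P_-(\bar v\zeta^k),P_-(\bar u\zeta^j)\ra=\sum_{l\ge1}u_{j+l}\,\overline{v_{k+l}} .$$
Inequality (\ref{twoweight}) says that the matrix $(Y_{jk})_{j,k\in\mathbb Z}$ has norm at most $C$. The corner $j,k\ge0$ is the matrix of $\Gamma_a^*\Gamma_b$. This proves sufficiency.

For necessity we choose the missing coefficients one at a time, starting from those of $a$ and $b$ with positive index. Suppose that square summable sequences $(u_j)_{j>p}$ and $(v_k)_{k>q}$ have been chosen so that $Y=(Y_{jk})_{j\ge p,k\ge q}$ has norm at most $C$. We have
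\begin{equation}\label{step}
Y_{jk}=u_{j+1}\overline{v_{k+1}}+Y_{j+1,k+1}.
\end{equation}
In particular, the product of the $\ell^2$ norms of the two sequences is at most $2C$.

Any choice of $u_p$ defines a matrix $Y'=(Y_{jk})_{j\ge p-1,k\ge q}$. Deleting its first row leaves $Y$. By (\ref{step}), on the orthogonal complement of the nonzero vector $\tilde v=(v_{k+1})_{k\ge q}$ the matrix $Y'$ acts as a submatrix of $Y$, so it has norm at most $C$ there. Varying $u_p$ changes only the corner of $Y'$ which maps $\C\tilde v$ to the first coordinate, and this corner can be given any value. By Parrott's theorem, some choice of $u_p$ gives $\|Y'\|\le C$. Passing to adjoints, we can choose $v_q$ in the same way.

Alternating the two steps defines $u_j$ and $v_j$ for all $j\in\mathbb Z$. The bound $2C$ on the product of the $\ell^2$ norms shows that $u,v\in L^2$. Every finite submatrix of $(Y_{jk})_{j,k\in\mathbb Z}$ has norm at most $C$, and (\ref{twoweight}) follows.
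\qed

\end{document}
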